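# Nearly Tight Low Stretch Spanning Trees for Every Graph

Claude

*Autonomous unpublished manuscript*

**Abstract**

Let $G$ be a connected graph on $n$ vertices, and let $k$ be the least integer such that the $k$-th diamond graph is not a minor of $G$; always $k=O(\log n)$. We prove that for every choice of edge lengths, $G$ has a distribution over spanning trees in which every edge has expected stretch $O(k\,(\log\log n)^2\log\log\log n)$. For some choice of lengths, stretch $\Omega(k)$ is necessary. Diamond minors therefore determine the optimal stretch of each individual graph up to a $\mathrm{poly}(\log\log n)$ factor. The main tool is a strong diameter partition whose local cutting rate is governed by minors rather than by volume growth.

## 1 Introduction

Let $G=(V,E)$ be a connected simple graph on $n\ge16$ vertices. Given lengths $\ell:E\to\mathbb R_{>0}$, write $d_H$ for the shortest path metric of a subgraph $H$. Define

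$$\mathrm{stretch}(G)=\sup_\ell\ \min_{\mathcal T}\ \max_{uv\in E}\ \mathbb E_{T\sim\mathcal T}\left[\frac{d_T(u,v)}{d_G(u,v)}\right],$$

where $\mathcal T$ ranges over distributions on the spanning trees of $G$.

Alon, Karp, Peleg and West [4] proved the bound $\exp(O(\sqrt{\log n\log\log n}))$. Elkin, Emek, Spielman and Teng [10] made it polylogarithmic. Abraham, Bartal and Neiman [1] reached $O(\log n\log\log n(\log\log\log n)^3)$, and Abraham and Neiman [3] reached $O(\log n\log\log n)$. Recently Hajiaghayi [14] proved $O(\log n)$.

The last bound is attained by the diamond graphs [13]. Here $\Diamond_0$ is an edge, and $\Diamond_{k+1}$ arises from $\Diamond_k$ by replacing each edge with two parallel paths of two edges. Bounds independent of $n$ are known for embeddings into random trees of outerplanar graphs [13], of graphs of bounded outerplanarity [9, 8], and of graphs of bounded pathwidth [15].

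Our main result replaces $\log n$, for all graphs, by a parameter that is also a lower bound. Let $k(G)$ be the least $k$ such that $\Diamond_k$ is not a minor of $G$. Then $k(G)\le\log_4n+O(1)$.

**Theorem 1.** *For every connected graph $G$,*

$$\Omega(k(G))\le\mathrm{stretch}(G)\le O\big(k(G)\cdot(\log\log n)^2\cdot\log\log\log n\big).$$

**Remark 1.** *The natural conjecture is $\mathrm{stretch}(G)=\Theta(k(G))$, and we do not prove it. The bound of [14] remains the better one when $k(G)$ is within a factor $(\log\log n)^2\log\log\log n$ of $\log n$. On those graphs Theorem 1 shows that it is optimal up to this factor. We make no claim about running time.*

### 1.1 Techniques

We give each 2-connected graph a *rank* smaller than $2k(G)$, which counts alternations of series and parallel composition. The construction deletes edges in phases. Each phase lowers the rank of a block, and on average an edge pays $\mathrm{poly}(\log\log n)$ for each unit of rank that it loses.

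**Decomposition stretch.** In [12, 1], an edge is cut at a rate given by a local volume ratio, and these rates telescope to $\log n$. In our partition, the rate is the difference between the rank of the current block and the rank near the edge. We use the cones of [10], truncated exponential radii as in [7], and the idea of [2] of connecting each new cluster to all neighboring old clusters. The new observation is that if many clusters threaten one edge, then these clusters assemble subgraphs of high rank into a subgraph of still higher rank.

**Scales at which the rank does not drop.** The rank may stay constant over many scales, and we cannot pay for all of them. Depending on its parity, subgraphs of full rank either cannot be arranged in parallel or cannot be arranged in series. In the first case we contract the graph onto them, as in [11], and obtain a graph of constant stretch. In the second case we protect them from being cut, which is cheap because a cycle passes through few of them.

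**Radius stretch.** Each phase lengthens the paths of previously cut edges, and these losses must not multiply. Following [1], we build highways, that is, shortest paths that are committed to the tree. A heavy-path argument shows that after $O(\log\log n)$ scales almost all traffic can be put on highways. As in [14], cuts near a highway are charged by their distance from it.

### 1.2 Applications

The graph $\Diamond_k$ has a $K_{2,2^k}$ minor and a cycle with $2^{k+1}$ edges. Hence graphs with no $K_{2,t}$ minor, and graphs with no cycle of more than $t$ edges, have stretch $\log t\cdot\mathrm{poly}(\log\log n)$. Conversely, stretch $\Omega(\log n)$ forces a diamond minor on $n^{1/\mathrm{poly}(\log\log n)}$ vertices. By the equivalence of distances and capacities [6], Theorem 1 also holds for the expected congestion of random spanning trees.

### 1.3 Structure of the Paper

Section 2 defines the rank. Section 3 states two partition lemmas and builds highways. Section 4 describes a phase and proves Theorem 1. Section 5 proves the partition lemmas. Appendix A treats graphs with no $K_{2,t}$ minor, and Appendix B proves a claim about minors.

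## 2 Ranks

A graph is *nonseparable* if it is a single edge or is 2-connected. For a connected graph $H$, let $\mathrm{size}(H)$ be the maximum of its diameter and its largest edge length.

Let $N_0$ be an edge whose ends are its terminals. Let $N_{j+1}$ consist of two copies of $N_j$, composed in series if $j$ is even and in parallel if $j$ is odd. Thus $N_{2k}=\Diamond_k$.

**Definition 1** (rank). *The rank $\mathrm{rk}(X)$ of a nonseparable graph is the largest $j$ such that, for all distinct $a,b\in X$, there is an $N_j$ minor of $X$ whose terminal branch sets contain $a$ and $b$. A $j$-gadget is a nonseparable subgraph of rank at least $j$.*

Only an edge has rank $0$, and all subgraphs of $G$ have rank below $2k(G)$. If $H\subseteq X$ are nonseparable, then $\mathrm{rk}(H)\le\mathrm{rk}(X)$, because any two vertices of $X$ have disjoint paths to $H$.

Let $H_1,\dots,H_t$ be disjoint subgraphs.

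- They are *in series* if there are $t$ disjoint paths, joining $H_i$ to $H_{i+1}$ cyclically, with no inner vertex in any $H_i$.
- They are *in parallel* if there are disjoint connected sets $A,B$ outside them such that each $H_i$ has distinct vertices $a_i,b_i$ adjacent to $A,B$ respectively.

**Claim 1.** *A nonseparable graph has rank greater than $j$ in each of the following cases.*

1. *$j$ is even and five $j$-gadgets are in series.*
2. *$j$ is odd and four $j$-gadgets are in parallel.*
3. *$j$ is odd and there is a $K_{2,12}$ minor in which each of the twelve branch sets on the large side contains a $j$-gadget.*

The proof is in Appendix B.

## 3 Highways

A *frame* of a graph is a connected spanning subgraph $F$ with a root $o_Y$ chosen in each block $Y$. A $u$–$v$ path in $F$ traverses a fixed sequence of blocks, entering $Y$ at $a_Y$ and leaving at $b_Y$. Put

$$D_F(u,v)=\sum_Y\big(d_Y(a_Y,o_Y)+d_Y(b_Y,o_Y)\big),$$

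and let $D_F^*$ be the same sum over the 2-connected blocks only. Both satisfy the triangle inequality, as one sees by replacing each block with a star. We have $D_F\ge d_F$, with equality when $F$ is a tree.

When a rooted graph is replaced by a connected spanning subgraph, each new block is rooted at its vertex toward the old root $o$, unless stated otherwise. Then $D(x,o)=d(x,o)$ in the new subgraph.

A *slab of width $R$* is a graph $W$ with nonnegative lengths, heights $h$ lying in an interval of length $R$, and a rooted spanning forest. We require $|h(u)-h(v)|\le\ell(uv)$ on every edge, and $h(x)=h(p)+\ell(px)$ when $p$ is the parent of $x$. The roots of the forest are the *sources*.

**Lemma 2.** *Let $Y$ be 2-connected of rank $\psi$, let $W\subseteq Y$ be a slab of width $R$, and let $0<\Delta\le R$. Put $\kappa=\lfloor\log_2\psi\rfloor+2$ and $\lambda=\log(2\kappa R/\Delta)$. There are a random spanning subgraph $W'\subseteq W$, whose components we call cells, and random integers $1\le J(Z)\le2\psi$ for the nonseparable subgraphs $Z\subseteq W$, such that:*

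1. *Each cell has size at most $4R$. It has a designated source $y$ with $d_{W'}(y,x)\le h(x)-h(y)+\Delta$ for all its vertices $x$.*
2. *$\Pr[Z\not\subseteq W']=O(\mathrm{size}(Z)/\Delta)\cdot\mathbb E[\Lambda(Z)]$, where $\Lambda(Z)=\lambda+(\kappa+\lambda)(J(Z)-1)$.*
3. *If $J(e)>1$, then every nonseparable subgraph of $W'$ that contains $e$ and has size at most $\Delta/(12\kappa)$ has rank at most $\psi-J(e)/2$.*

**Lemma 3.** *Suppose a slab of width $R$ has no $K_r$ minor in which every branch set contains a source. For $0<\Delta\le R$, it has a random spanning subgraph satisfying Lemma 2(1) in which each edge $e$ is missing with probability $O((r+\log(2R/\Delta))\,\ell(e)/\Delta)$.*

Both lemmas are proved in Section 5.

**The radial step.** Let $Y$ be a rooted 2-connected graph, let $P$ be a shortest path ending at $o_Y$, and let $\eta\le1/9$. See Figure 1. When $P=\{o_Y\}$, we call this a *halving step*.

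> `radial-step`$(Y,P,\eta)$:
>
> 1. Let $h=d_Y(\cdot,P)$ and fix a shortest path forest rooted at $V(P)$.
> 2. Choose $\xi\in[0,1]$ uniformly, and put $t_s=(9/8)^{s+\xi}$ for $s\in\mathbb Z$.
> 3. Apply Lemma 2 independently to each slab $\{t_s\le h<t_{s+1}\}$, with $R=t_s/8$ and $\Delta=\eta t_s$. The sources are the vertices whose parent lies outside the slab.
> 4. Keep $P$, the cells, and the edge from each designated source to its parent.

Figure 1: the `radial-step` algorithm.

For an edge lying in no slab, set $J(e)=1$.

**Claim 4.** *The output $Y'$ is connected, the edges of $P$ are bridges, and:*

1. *$d_{Y'}(x,P)\le(1+9\eta)h(x)$.*
2. *Every 2-connected block containing $x$ has size at most $h(x)/2$.*
3. *For $e=uv$, put $\tau=h(u)+h(v)+\ell(e)$. Then $D_{Y'}(u,v)=O(\tau)$, the blocks between $u$ and $v$ have size $O(\tau)$, and*
$$\tau\cdot\Pr[e\notin Y']=O(\ell(e)/\eta)\cdot\mathbb E[\Lambda(e)].$$

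*Proof.* Each cell is attached by one edge to a lower slab or to $P$. The error on the way from $x$ to $P$ is at most $\sum_{t_s\le h(x)}\eta t_s\le9\eta h(x)$, which gives (1). Every 2-connected block lies in a cell, which gives (2).

The first two assertions of (3) follow because $P$ is a shortest path. If $\ell(e)\ge\min(h(u),h(v))$, then $\tau\le4\ell(e)$. Otherwise a threshold separates $u$ from $v$ with probability $O(\ell(e)/\tau)$. If none does, Lemma 2(2) applies with $\Delta=\Theta(\eta\tau)$. □

### 3.1 Moving the traffic onto highways

Fix $m=C_0\lceil\log\log n\rceil$, where $C_0$ is a sufficiently large constant. A *supply* on $Y$ is a function $\nu:V(Y)\to\mathbb R_{\ge0}$, regarded as traffic sent to the root. Its cost is $\Phi=\sum_x\nu(x)d_Y(x,o_Y)$.

> `highways`$(Y,\nu)$, with $\eta=1/m$ throughout:
>
> 1. Repeat $m$ times: apply a halving step to every 2-connected block.
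> 2. In every 2-connected block, find the vertex at which the most traffic enters on its way to $o_Y$. Apply a radial step, with $P$ a shortest path from this vertex to the root of the block.

Figure 2: the `highways` algorithm.

**Lemma 5.** *The output $F$ satisfies $D_F(x,o_Y)=O(d_Y(x,o_Y))$ for all $x$, and*

$$\sum_x\nu(x)D_F^*(x,o_Y)=O(2^{-m}\log n)\,\Phi.$$

*For each deleted edge, the two $O(\tau)$ bounds of Claim 4(3) remain valid in $F$.*

*Proof.* A halving step multiplies distances to the root of a block by at most $1+9/m$. The last step multiplies them by at most $5$. No step increases the size of a 2-connected block. This proves the first and last assertions.

Consider the blocks present after line 1 that lie in slab $s$ of the first step. They have size at most $2^{-m}t_s$. Let $M_s$ be the total supply at initial height at least $t_s$; only this supply passes through them.

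Traffic that enters a block at the chosen vertex uses only bridges there after line 2. For traffic entering at any other vertex, the total amount traveling together at least doubles. For traffic from $x$, this happens at most $\log_2(M_s/\nu(x))$ times in the slab. By the entropy bound, the slab contributes at most

$$O(2^{-m}t_s)\sum_{x:\,h(x)\ge t_s}\nu(x)\log_2\frac{M_s}{\nu(x)}=O(2^{-m}t_sM_s\log n).$$

Finally, $\sum_st_sM_s\le9\Phi$. □

## 4 Reducing the Rank

Let $X\subseteq G$ be 2-connected, with rank $\psi$, root $o$, and a supply $\nu$ of cost $\Phi$. A *phase* produces a random frame $F$ of $X$ whose blocks all have rank below $\psi$. For an absolute constant $C_1$, it will satisfy

$$\mathbb E\sum_x\nu(x)D_F(x,o)\le C_1\Phi,\qquad \mathbb E\sum_x\nu(x)D_F^*(x,o)\le\Phi/2. \tag{1}$$

For every edge $e=uv$, it will also satisfy

$$\mathbb E\big[D_F(u,v)\mathbf 1_{e\notin F}\big]=O(\ell(e))\cdot\mathbb E\Big[1+\sum_{\text{steps}}w\cdot\Lambda(e)\Big]. \tag{2}$$

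The sum is over the steps applied to a block containing $e$. It has at most $m+1$ radial steps, with weight $w=m$, and $O(m)$ further steps, with weight $w=1$.

### 4.1 Odd rank

Let $\mathcal H$ be a family of 2-connected subgraphs of $X$. Partition $V(X)$ into connected sets, all but at most one of which contain a member of $\mathcal H$, and contract each set. We call the result an *$\mathcal H$-contraction*.

**Lemma 6.** *Suppose all $\mathcal H$-contractions exclude a fixed clique minor and have stretch $O(1)$. Then $X$ has a random frame $F$ with*

$$\mathbb E\,D_F(x,o)=O(d_X(x,o)),\qquad \mathbb E\big[D_F(u,v)\mathbf 1_{uv\notin F}\big]=O(\ell(uv)).$$

*Moreover, once halving steps have been applied to all 2-connected blocks at least a sufficiently large constant number of times, no block belongs to $\mathcal H$.*

*Proof.* First select $\{o\}$, of size $0$. Then scan $\mathcal H$ by nondecreasing size, selecting $H$ if its distance from everything already selected is at least $\mathrm{size}(H)$. The distance between two selected subgraphs is at least the size of either. Let $g(x)$ be the distance from $x$ to their union.

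We grow a region around each selected subgraph. Put $t_s=2^{s+\xi}$ with $\xi\in[0,1]$ uniform, and suppose the vertices with $g<t_s$ have been assigned. In the graph induced on $\{g<t_{s+1}\}$, contract each region and lengthen its incident edges by $2t_s$. The distance to the regions makes this a slab of width $4t_s$, with the regions as sources.

By the clique minor assumption, Lemma 3 applies with $r=O(1)$ and $\Delta=t_s$. Each cell contains exactly one source, because distinct sources are more than $\Delta$ apart. Add each cell to its region.

In the end, $x$ is joined to its selected subgraph by a path of length $O(g(x))$ inside its region. An edge $uv$ joins different regions with probability

$$O\left(\frac{\ell(uv)}{g(u)+g(v)+\ell(uv)}\right).$$

Choose a center in each selected subgraph, and let $h(x)$ be the distance from $x$ to its center inside its region. Give an edge $uv$ between regions the length $\ell'(uv)=h(u)+\ell(uv)+h(v)$. The separation of the selected subgraphs implies $\ell'(uv)=O(g(u)+g(v)+\ell(uv))$. Thus the expectation of $\ell'(uv)$, taken as zero inside a region, is $O(\ell(uv))$. Separation from $\{o\}$ similarly gives $h(x)=O(d_X(x,o))$.

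Contracting the regions gives an $\mathcal H$-contraction. Take a random spanning tree of it with constant expected stretch under $\ell'$. Let $F$ consist of its edges and the regions, each rooted at its center. Summing along shortest paths gives both bounds.

Finally, let $x\in H\in\mathcal H$. Some selected $H'$ of size at most $\mathrm{size}(H)$ lies within distance $\mathrm{size}(H)$ of $H$, so $g(x)\le2\,\mathrm{size}(H)$. The selected subgraph of the region of $x$ is either $H'$ or at distance $O(\mathrm{size}(H))$ from $H'$. In both cases its size is $O(\mathrm{size}(H))$, and hence $h(x)=O(\mathrm{size}(H))$. After $i$ halving steps, a 2-connected block containing $x$ has size at most $2^{-i}h(x)$. For large constant $i$, it cannot be $H$. □

Suppose $\psi$ is odd, and let $\mathcal H$ be the family of $\psi$-gadgets. By Claim 1(3), no $\mathcal H$-contraction has a $K_{2,13}$ minor. By Lemma 14 in Appendix A, each has stretch $O(1)$.

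The phase applies Lemma 6 and then runs `highways` on every 2-connected block. The supply in a block places each unit of traffic at both its entry and its exit. Lemmas 5 and 6 and Claim 4 give (1) and (2), and no $\psi$-gadget remains.

### 4.2 Even rank

In this subsection, *gadget* means $\psi$-gadget. By Claim 1(1), no five gadgets of $X$ are in series.

The phase first runs `highways`$(X,\nu)$. Each block $Y_0$ that is still a gadget then undergoes *protected steps* $i=1,2,\dots$. Put $r_i=2^{-i}\mathrm{size}(Y_0)$. Let $U_i(Y)$ be the union of all gadgets of $Y$ with size at most $2^{-m}r_i$. Step $i$ is applied to every current block $Y\subseteq Y_0$ that is a gadget.

> `protected-step`$(Y,i)$:
>
> 1. Let $\ell_i$ be $0$ on $U_i(Y)$ and equal to $\ell$ elsewhere. Let $h$ be the $\ell_i$-distance from $o_Y$, and fix a shortest path tree.
> 2. For $s\ge1$, choose independent uniform thresholds $t_s\in[(2s-1)r_i,2sr_i]$. Put $t_0=0$.
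> 3. Apply Lemma 2 independently to the slabs $\{t_s\le h<t_{s+1}\}$, with lengths $\ell_i$, $R=3r_i$ and $\Delta=r_i$.
> 4. Keep the cells and the edges from designated sources to their parents.

Figure 3: the `protected-step` algorithm.

Edges of $U_i(Y)$ are not deleted. Each gadget defining $U_i(Y)$ therefore survives inside one block. Consequently, a resulting block that is not a gadget has $\ell_i=\ell$ and size $O(r_i)$.

Fix a block $Y$ entering step $i$, and write $r=r_i$, $U=U_{i-1}(Y)$ and $\gamma=2^{-m}r_{i-1}$. By the preceding step, or by the choice of $r_0$ when $i=1$, all edges of $Y$ have length $O(r)$. Also, contracting $U$ leaves a graph of radius $O(r)$. In particular, the steps terminate.

Measure lengths by either $\ell$ or $\ell_i$. A path in $Y$ is *taut* if its intersection with each component of $U$ is empty or a shortest path of that component. Any two vertices are joined by a taut path whose length outside $U$ is $O(r)$.

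**Claim 7.** *Let $Q$ be taut, and let $Q'$ be a subpath with length more than $16\gamma$ in $U$. There is a subgraph $S$, consisting of five gadgets of size at most $\gamma$ and a subpath of $Q$ within distance $\gamma$ of $Q'$, that meets every path of $X$ between the ends of $Q$.*

*If the ends of $Q$ are also joined by a path of $X$ with no inner vertex in $Y$, then no such $Q'$ exists.*

*Proof.* Edges of $U$ have length at most $\gamma$. We can therefore greedily choose five edges of $Q'\cap U$ that are pairwise more than $2\gamma$ apart along $Q$. For each, choose a gadget of size at most $\gamma$ containing it.

By tautness, these gadgets are disjoint, and each meets $Q$ only within distance $\gamma$ of its chosen edge. Thus $Q$ supplies four disjoint paths joining consecutive gadgets. Let $S$ consist of the gadgets and the part of $Q$ from its first to its last vertex in them.

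A path between the ends of $Q$ that avoids $S$, or has no inner vertex in $Y$, would supply a fifth connecting path. The five gadgets would then be in series. □

**Claim 8.** *Every edge $e$ of $Y$ lies in a gadget of $Y$ of size $O(r)$. Hence an edge is unprotected in only $O(m)$ of the protected steps applied to it.*

*Proof.* We may assume $e\notin U$. We may also assume $U\ne\emptyset$, since otherwise $Y$ is the required gadget. Take a spanning tree of $Y$ that contains a spanning forest of $U$ and becomes a shortest path tree when $U$ is contracted.

Since $Y$ is 2-connected, there is a sequence of fundamental cycles $\Gamma_1,\dots,\Gamma_p$ such that $e\in \Gamma_1$, consecutive cycles share an edge, and only $\Gamma_p$ has an edge in $U$. The tree edges of $\Gamma_1,\dots,\Gamma_{p-1}$ form a subtree with no edge in $U$, so its diameter is $O(r)$.

The non-tree edge of $\Gamma_p$ lies outside $U$. Make the rest of $\Gamma_p$ taut under $\ell$ by replacing its subpaths in $U$. By Claim 7, the new cycle has length $O(r)$. It keeps all its edges outside $U$ and still has an edge in $U$.

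The union of the cycles and a small gadget containing that edge is 2-connected, has size $O(r)$, and has rank $\psi$. It follows that $e$ was protected in all steps up to $i-m-O(1)$. □

**Claim 9.** *Let $a,b\in Y$ have $\ell_i$-distance $O(r)$. After step $i$, an $a$–$b$ path meets $O(1)$ cells in expectation. If $ab$ is an edge, this also holds conditioned on its deletion.*

*Proof.* Use the lengths $\ell_i$. Let $h_0$ be the least height on a shortest $a$–$b$ path. For a large constant $C$, consider those intervals

$$I_t=[h_0-2tCr,\ h_0-(2t-1)Cr],\qquad t\ge1,$$

that lie above $Cr$.

Take a taut path from $a$ to $o_Y$ with length $O(r)$ outside $U$. It has a subpath of length at least $Cr/2$ with heights in $I_t$. By averaging, this contains a subpath of length $O(\gamma)$ with length more than $16\gamma$ in $U$. Claim 7 gives a subgraph $S_t$ separating $a$ from $o_Y$. Since $S_t$ lies below $h_0$, it also separates $b$ from $o_Y$.

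A threshold splits $S_t$ with probability $O(\gamma/r)$. Apply Lemma 2(2) to its five gadgets and to the edges of its path. The probability that $S_t$ does not lie in one cell is $O(2^{-m}m\log n)\le1/2$.

These events depend on disjoint sets of thresholds and slabs. They are therefore independent of each other and of the deletion of $ab$. If $S_t$ lies in one cell, both paths to the root meet that cell, and the $a$–$b$ path meets $O(t)$ cells. The same bound holds if $I_t$ does not lie above $Cr$. Summing the geometric tail proves the claim. □

We now verify (2). Close the current path between the ends of a deleted edge $e$ into a cycle using $e$. This cycle traverses at most eight blocks that are gadgets. Otherwise, taking every second one would give five gadgets in series.

Suppose one of these blocks enters step $i$. By Claim 7, the entry and exit of the cycle have $\ell_i$-distance $O(r_i)$. By Claim 9, the new blocks between them that are not gadgets contribute $O(r_i)$ to $D_F$ in expectation. The gadget blocks are accounted for in later steps, and the $r_i$ decrease geometrically. Hence:

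- An edge deleted in protected step $i$ has conditional expected final distance $O(r_i)$.
- An edge deleted in a radial step has conditional expected final distance $O(\tau)$.

Together with Lemma 2(2) and Claims 4 and 8, this proves (2).

Since $\Lambda(e)=O(m\log n)$, the same estimate shows that the protected steps multiply distances in $Y_0$ by $O(m^2\log n)$ in expectation. They affect only the part of the traffic counted by $D^*$ in Lemma 5. The final expected cost of this part is $O(2^{-m}m^2\log^2n)\Phi\le\Phi/2$. This proves (1).

### 4.3 Bounding the expected stretch

*Proof of Theorem 1.* Fix lengths $\ell$ and weights $c_e\ge0$. Start with the frame $G$ and arbitrary roots. While there is a 2-connected block, apply a phase to it. Its supply at $x$ is the total weight of the deleted edges whose paths enter or leave the block at $x$. Consider

$$\Psi=\sum_{uv\notin F}c_{uv}\big(D_F(u,v)+2C_1D_F^*(u,v)\big).$$

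By (1) and the triangle inequality, a phase does not increase the expected contribution of previously deleted edges. The final value of $\mathbb E\Psi$ is therefore at most a constant times the weighted sum of (2) over all edges and phases.

Fix an edge $e$ and an execution. Let $Y_1,Y_2,\dots$ be the blocks containing $e$ at its successive halving steps, over all phases. There are at most $2mk(G)$ of them. Let $\psi_s=\mathrm{rk}(Y_s)$, and put $\psi_s=0$ after the sequence ends. The sequence $\psi_s$ is nonincreasing.

Assign to index $s$ halving step $s$ and all steps of (2) before halving step $s+1$. Their total weight is $O(m)$. Consider one of them, with parameters $R$ and $\Delta$ at $e$.

The block $Y_{s+1}$, if it exists, has size $O(R)$. Each halving step halves the size. The protected steps and Lemma 6 increase it by at most a constant factor, once per $m$ halving steps. Also $R/\Delta=O(m)$ and $\kappa=O(m)$. Hence, for some $p=O(\log m)$, the block $Y_{s+p}$ has size at most $\Delta/(12\kappa)$.

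Lemma 2(3) now gives $J(e)-1\le2(\psi_s-\psi_{s+p})$. If $Y_{s+p}$ does not exist, this follows from $J(e)\le2\psi_s$. Thus

$$\sum_{\text{steps}}w\,\Lambda(e)\le\sum_sO(m)\big(\log m+m(\psi_s-\psi_{s+p})\big)=O(k(G)\,m^2\log m).$$

So for every $c$, some spanning tree $T$ satisfies

$$\sum_{uv\in E}c_{uv}d_T(u,v)=O(k(G)\,m^2\log m)\sum_{e\in E}c_e\ell(e).$$

By the minimax theorem, one distribution achieves this ratio for every edge. Summing along shortest paths gives the upper bound.

For the lower bound, take a $\Diamond_{k(G)-1}$ minor. Give length $\varepsilon$ to edges inside its branch sets, length $1$ to one representative of each of its edges, and a very large length to all other edges. As $\varepsilon\to0$, the metric on representatives of the branch sets tends to the diamond metric. Every distribution over dominating tree metrics distorts the unit-length $\Diamond_k$ by $\Omega(k)$ [13], and the bound follows. □

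## 5 Strong Diameter Probabilistic Partitions

In a slab, give the arc $(a,b)$ the *reduced length*

$$\ell(ab)+h(a)-h(b)\in[0,2\ell(ab)].$$

Fix parameters $\delta\le R$ and $\rho$. A *cone* with apex $y$ consists of the remaining vertices within reduced distance $\delta(1+\theta)$ of $y$ in the remaining graph. Here $\theta\in[0,1]$ is drawn independently with density proportional to $e^{-\rho\theta}$.

A cone contains all descendants of its vertices, so removing it leaves a slab. Each of its vertices $x$ is joined to $y$ inside it by a path of length at most $h(x)-h(y)+2\delta$.

To *cut at $v$* is to remove a cone whose apex is the source of $v$. This removes every remaining vertex within distance $\delta/2$ of $v$. Except in line 1(b) of Figure 4, each cone becomes a cell with its apex designated.

The algorithm has stages $j=1,2,4,\dots,2^{\kappa-1}$. Only the last has $j>\psi$. For a large constant $C$, stage $j$ uses

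$$\delta_j=\frac\Delta6\max\Big(\frac1j,\frac1\kappa\Big),\qquad \rho_j=\lceil C(j+\lambda)\rceil.$$

A stage proceeds in rounds, separately in each component. Along one *history*, round $i$ starts with a connected graph $W_i$, and $W_1\supset W_2\supset\cdots$. The *layer* of round $i$ is $L_i=W_i\setminus W_{i+1}$. If we stop the history in round $b$, we put $L_b=W_b$.

> Round $i$ of stage $j$, with current component $K$, initially $W_i$:
>
> 1. Skip this line in the last stage. Otherwise consider in turn each pair $a<a'<i$ whose layers are both adjacent to $K$. Add the two contracted layers to $K$, and join them by a new edge. Let $B$ consist of the vertices of $K$ in the block of that edge.
>
>    (a) Suppose $B$ contains a $(\psi-j+1)$-gadget $H$ of size at most $\delta_j/2$. Fix two disjoint paths, called *strands*, from $H$ to the two contracted layers. Cut at a vertex of $H$.
>
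>    (b) Otherwise, partition $B$ by stage $2j$, treating vertices whose parent is outside $B$ as sources. For $c\in B$, let $K_c$ be the component of $K-(B\setminus\{c\})$ containing $c$. If $c$ was designated, cut at $c$ in $K_c$ and designate the apex instead. If not, remove a cone with apex $c$ from $K_c$. In both cases, add the cone to the cell of $c$.
>
>    Continue with the next pair separately in every remaining component.
>
> 2. Choose *targets* in $K$: one neighbor of each earlier layer adjacent to $K$, one neighbor of each cone from line 1 adjacent to $K$, and the first vertex in $W_i$ of each strand of round $i-1$, if that vertex lies in $K$.
>
>    Fix $v_0\in K$ and shortest paths in $K$ from $v_0$ to the targets. Cut at $v_0$. For each path in turn, while its target remains, cut at the successor of its last removed vertex.
>
> 3. Start round $i+1$ in every remaining component.

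Figure 4: one round of the partition algorithm.

In line 1, the set $B$ is connected, and each component of $K-B$ has just one neighbor in $B$. Hence every nonseparable subgraph of $K$ lies in $B$ or in one $K_c$.

The cones of line 2 have a connected union containing all targets. Therefore:

- Each layer $L_i$ is connected.
- It is adjacent to every earlier layer that is adjacent to $W_i$.
- It contains the first vertex in $W_i$ of every strand of round $i-1$ that enters $W_i$.

Round $a$ *spans* a later round $b$ if $L_a$ is adjacent to $W_b$. It then spans all rounds in $(a,b]$.

A *tower* of height $0$ is a pair of consecutive rounds. A tower of height $q+1$ consists of two disjoint towers of height $q$ and one further round spanning all their rounds.

**Claim 10.** *No history of stage $j$ contains a tower of height $8j$.*

*Proof.* Call a gadget in the layers of a tower *linked* if, for any two rounds $a,a'$ spanning the whole tower, it has disjoint paths to $L_a$ and $L_{a'}$ through the tower's layers.

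First consider a tower $\{i,i+1\}$. In the last stage, an edge between $L_i$ and $L_{i+1}$ is a linked $0$-gadget. In any other stage, fix $a,a'$ spanning the tower. Line 1(b) removes all neighbors of both layers, so round $i$ applied line 1(a) to this pair. It placed a $(\psi-j+1)$-gadget $H$ in $L_i$.

Contract $L_a$ and $L_{a'}$, and consider these two vertices together with $L_i\cup L_{i+1}$. No single vertex separates $H$ from both of them. Indeed, if the vertex is outside $L_i$, then $L_i$ provides a connection. If it is inside $L_i$, one strand avoids it. That strand either reaches its destination within $L_i$ or first leaves $L_i$ for $L_{i+1}$, which provides a connection. Menger's theorem gives the two disjoint paths. At height $0$, the gadget may depend on the pair $a,a'$; this suffices below.

Suppose towers of height $q$ provide such a $g$-gadget for each spanning pair. A tower of height $q+8$ contains five rounds that all span five disjoint towers of height $q$.

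If $g$ is even, use the five layers to connect gadgets from these five towers in series. If $g$ is odd, use two layers to connect four gadgets in parallel, through minimal trees. The resulting 2-connected subgraph is a $(g+1)$-gadget by Claim 1. It meets two of the connecting layers, so it is linked.

A tower of height $8j$ would thus give a subgraph of $Y$ of rank greater than $\psi$. □

Say that $a$ *reaches $b$ in $u$ moves* if there is a sequence from $a$ to $b$, with at most $u$ moves, in which each round spans the next.

**Claim 11.** *Suppose a history has no tower of height $q$. Then fewer than $2^{2q+1}$ rounds span any given round, and at most $1000^{2q+1}(1.01)^u$ rounds reach it in $u$ moves.*

*Proof.* Assign a *grade* to each interval of rounds. A single round has grade $0$. Otherwise, let $p$ be the largest height of a tower in the interval. The grade is $2p+2$ if the interval contains two disjoint towers of height $p$, and $2p+1$ if it does not. All grades are at most $2q$.

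Suppose two disjoint intervals have grade at least $g$, and the last round of the first spans all of the second. By the definitions, any interval containing both has grade at least $g+1$.

Let $(c_0,b]$ have grade $g$. Let $c_1<\dots<c_d$ be its rounds that span $b$, and put $I_i=(c_{i-1},c_i]$. Iterating the observation shows that fewer than $2^{s+1}$ of the $I_i$ have grade at least $g-s$. In particular, $d<2^{g+1}$.

A round in $I_i$ that reaches $b$ in $u$ moves reaches $c_i$ in $u-1$ moves. To see this, note that its sequence reaches or passes $c_i$ before the last move, and shorten the move that does so. No round strictly between $c_d$ and $b$ reaches $b$.

We show by induction on $u$ that at most $1000^{g+1}(1.01)^u$ rounds of the interval reach $b$. The case $u=0$ is clear. In the inductive step, their number is at most

$$1+1000^{g+1}(1.01)^{u-1}\Big(1+\sum_{s\ge1}\frac{2^{s+1}}{1000^s}\Big)\le1000^{g+1}(1.01)^u.\qquad\square$$

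Let $Z$ be a connected subgraph of the remaining graph, with diameter at most $2R$. Follow its history until one of its vertices is removed or passed to the next stage. A cone of this history *threatens* $Z$ if the reduced distance from its apex to $Z$ is at most $2\delta$.

**Claim 12.** *Suppose no history has a tower of height $q$, and $\rho$ is an integer at least a sufficiently large constant times $q+\log(2R/\delta)$. From any state of the stage, the expected number of further threats to $Z$ is at most $e^{\rho/2}$.*

*Proof.* We use induction on the number of remaining vertices.

By Claim 11, a round has $2^{O(q)}$ pairs and targets. Successive cuts on a shortest path of line 2 are more than $\delta/2$ apart. Those threatening $Z$ are within distance $O(R)$ of each other. Each round therefore makes at most $2^{O(q)}R/\delta$ threats.

Suppose $Z$ survives a threat. Take a shortest reduced path from the apex to $Z$, and call the part after its last removed vertex the *tail*. The tail has reduced length less than $\delta$, and hence true length at most $2R$. Whenever a later cone hits the tail, shorten it to the part after its last removed vertex. If the tail meets the set $B$ in line 1(b), then either $Z$ meets $B$ or the cone at the relevant vertex $c$ reaches $Z$. In both cases the history ends.

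Call the threat *good* if it ends the history, or if its tail is hit fewer than $12\rho$ times without ending the history. The tail is always adjacent to the cone that last hit it. Hence the round of a good threat reaches the last round in $12\rho$ moves. By Claim 11, there are always at most

$$2^{O(q)}(R/\delta)(1.01)^{12\rho}\le e^{\rho/2}/2$$

good threats. It remains to show that each threat is good with conditional probability at least $1/2$.

Call a cone *late* if $\theta>1-1/\rho$. This has probability at most $3e^{-\rho}$. Apply the induction hypothesis to each successive tail. The probability that one of the first $12\rho$ hits is late is at most $36\rho e^{-\rho/2}\le1/4$.

Condition on a cone hitting the tail. If the tail is at reduced distance more than $\delta(2-1/\rho)$, the cone is late. Otherwise, the radius exceeds that distance by at least $\delta/(2\rho)$ with probability at least

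$$\frac{e^{-1/2}-e^{-1}}{1-e^{-1}}>\frac13.$$

In that event, the reduced length of the tail decreases by at least $\delta/(2\rho)$. Fewer than $2\rho$ such decreases are possible. By Chernoff's bound, the probability of surviving $12\rho$ hits, none of them late, is at most $e^{-\rho/2}\le1/4$. □

**Corollary 13.** *Under the same assumptions, the cones of the stage split a nonseparable subgraph $Z$ with probability $O(\rho\cdot\mathrm{size}(Z)/\delta)$.*

*Proof.* We may assume $\mathrm{size}(Z)\le\delta$. The reduced distances from an apex to the vertices of $Z$ differ by at most $2\,\mathrm{size}(Z)$. For a threatening cone, the density of $\theta$ gives

$$\Pr[\text{it splits }Z]\le\frac{2\rho\,\mathrm{size}(Z)}{\delta}\left(\Pr[\text{it meets }Z]+\frac1{e^\rho-1}\right).$$

Sum over the history. The first terms have expected sum at most $1$, and Claim 12 bounds the second terms. □

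*Proof of Lemma 2.* Run stage $1$ on each component of $W$, keep the edges inside cells, and then delete all edges longer than $2R$. Let $J(Z)$ be the last stage whose input contains $Z$.

A cone adds error at most $2\delta_j$. In line 1(b), moving the designation from $c$ to its source adds no error. The total error is thus at most $2\sum_j\delta_j\le\Delta$. The corresponding paths have length at most $2R$, so they survive the last deletion. This proves (1).

Assertion (2) is trivial if $\mathrm{size}(Z)>2R$. Otherwise, Claim 10 and Corollary 13 bound the probability by

$$O(\mathrm{size}(Z))\cdot\mathbb E\sum_{j\le J(Z)}\frac{\rho_j}{\delta_j}
=O\Big(\frac{\mathrm{size}(Z)}\Delta\Big)\cdot\mathbb E\sum_{j\le J(Z)}(j+\lambda)\min(j,\kappa).$$

Since $j$ ranges over powers of two, the last sum is $O(\Lambda(Z))$.

If $J(e)>1$, then stage $J(e)/2$ passed on a set $B$ containing $e$ in line 1(b). Every nonseparable subgraph of $W'$ containing $e$ lies in $B$. The failure of line 1(a) gives (3). □

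*Proof of Lemma 3.* Run a single stage without line 1, with $\delta=\Delta/2$, and delete edges longer than $2R$. Every layer contains a source. A tower of height $r$ would give $r$ pairwise adjacent layers, so there is no such tower. Apply Corollary 13. □

## A Graphs with No $K_{2,t}$ Minor

The ear-removal argument below follows the treatment of outerplanar graphs in [13].

**Lemma 14.** *For fixed $t$, connected graphs with no $K_{2,t}$ minor have stretch $O(1)$.*

*Proof.* Let $s$ be a large constant depending on $t$. A path is *long* if it has more than $s$ edges. A *long theta* consists of three internally disjoint long paths with the same ends.

*Graphs with no long theta have constant stretch.* Pass to the greedy $5s$-spanner [5]. Every cycle in it is more than $5s$ times as long as its longest edge. In a 2-connected block, take a cycle $C$ with the most edges. A *$C$-path* joins two vertices of $C$ and otherwise shares no vertex or edge with $C$.

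No $C$-path is long. Otherwise, by the choice of $C$, both arcs between its ends would be long, giving a long theta.

Choose a $C$-path $P$ and an arc $Q$ between its ends, with $Q$ having as few edges as possible. Suppose an inner vertex of $Q$ has degree at least three in the block. A second $C$-path starts there. By minimality, it avoids $P$ and ends outside $Q$.

The two paths divide $C$ into four arcs. Any two arcs form a cycle with one or both paths, so at least three arcs are long. Deleting the fourth leaves a long theta, a contradiction. Thus all inner vertices of $Q$ have degree two. If the block is just $C$, take $P$ to be one edge and $Q$ the rest.

In either case, $\ell(P)\le\ell(Q)/4$. Remove the edges and inner vertices of $Q$ from the block. By induction, take a random spanning tree of expected stretch $3$ in what remains. Add back $Q$ except for one edge, chosen with probability proportional to its length. The expected tree distance across an edge $e\in Q$ is at most

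$$\ell(e)+\frac{\ell(e)}{\ell(Q)}\big(\ell(Q)+3\ell(P)\big)\le3\ell(e).$$

*The general case.* For a 2-connected graph $X$, let $\omega(X)$ be the largest $w$ such that any two distinct vertices can be placed in the two poles of a $K_{2,w}$ minor. Like the rank, $\omega$ is monotone under 2-connected subgraphs. In our graph, $1\le\omega(X)<t$.

Let $\mathcal H$ consist of the 2-connected subgraphs $H\subseteq X$ with $\omega(H)=\omega(X)=w$. We first show that no three members are in parallel. Suppose they are, and consider two vertices $a,b$ of the subgraph in observation (A) of Appendix B. If two members lie in parallel between $a$ and $b$, we get $K_{2,2w}$.

Otherwise, say $a\in H_1$ and $b\in H_2$. By symmetry between $A$ and $B$, assume $a\ne b_1$. Join $a$ to $A$ by a path in $H_1-b_1$, and join $b$ to $B$ through $H_2$. Then $H_3$ supplies $w$ branch sets. The component of $b_1$ in what remains of $H_1$ supplies one more. In all cases we get $K_{2,w+1}$, contradicting $\omega(X)=w$.

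Next, suppose an $\mathcal H$-contraction contains a long theta. Contract further until the theta is spanning and each of its paths has exactly $s$ inner vertices. This graph excludes a fixed minor, so it has $O(s)$ edges [16].

Among the $s^3$ ways of choosing one inner vertex from each path, only $O(s^2)$ include an adjacent pair or the exceptional branch set. Choose any other triple. Its three branch sets contain members of $\mathcal H$. Each is adjacent to both remaining sides of the theta and to nothing else. Observation (B) of Appendix B puts three members in parallel, a contradiction.

Lemma 6 therefore applies. Ranks are bounded here, because $\Diamond_k$ has a $K_{2,2^k}$ minor. By Claim 4, a halving step with $\eta=1/9$ multiplies expected distances by a constant. We obtain a random spanning subgraph of constant expected distortion whose 2-connected blocks all have smaller $\omega$. Repeating fewer than $t$ times gives a spanning tree. □

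## B Proof of Claim 1

By monotonicity of the rank, it suffices in each case to treat pairs $a,b$ in a suitable 2-connected subgraph.

For (1), take the union of the five gadgets and their connecting paths. At least three gadgets contain neither $a$ nor $b$. Two of these lie on the same arc between $a$ and $b$. Join $a$ and $b$ to the two ends of that arc; if they lie in one gadget, use two disjoint paths in it. The two gadgets supply copies of $N_j$ in series.

For (2), we use the following observation.

**(A)** *Let $t\ge3$ nonseparable subgraphs be in parallel. Keep one attachment on each side of each subgraph, and shrink $A$ and $B$ to minimal trees. For distinct $a,b$ in the resulting 2-connected graph, two of the subgraphs lie in parallel between connected sets containing $a$ and $b$. The only possible exception is when $t=3$ and $a,b$ lie in different subgraphs.*

If $a,b\in A$, delete a tree edge between them. By minimality, each part is attached to some $H_i$, and one part is attached to at least two. Join the other part to $B$ through one of its subgraphs. The case $a,b\in B$ is symmetric. If $a,b$ lie in one $H_i$, join them to $a_i,b_i$ by disjoint paths. In every other case, join one vertex to $A$ and the other to $B$, using only the subgraphs that contain them. This proves (A), and (2) follows with $t=4$.

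For (3), we need one more observation.

**(B)** *Partition a 2-connected graph into sets $M,A,A'$, where $M$ is connected and adjacent to both other sets. Every nonseparable $H\subseteq M$ has disjoint paths to $A$ and $A'$ with inner vertices in $M$.*

Identify $A$ and $A'$ to single vertices. A vertex of $M$ cannot separate $H$ from both, by 2-connectivity. Neither identified vertex can do so, because $M$ is connected and adjacent to the other. Menger's theorem gives (B).

Extend the branch sets $A,B,M_1,\dots,M_{12}$ of the minor to a partition of the vertices. By (B), the gadget in $M_i$ has one path to $A$ and a disjoint path either to $B$ or to some other set $M_{f(i)}$.

The graph with edges $\{i,f(i)\}$ is 3-colorable, so it has an independent set of four indices. Add all the other sets $M_i$ to $B$, and extend $A$ and $B$ along the paths. The four remaining gadgets are in parallel, and (2) applies. □

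## References

[1] I. Abraham, Y. Bartal and O. Neiman. Nearly tight low stretch spanning trees. FOCS 2008; arXiv:0808.2017.

[2] I. Abraham, C. Gavoille, A. Gupta, O. Neiman and K. Talwar. Cops, robbers, and threatening skeletons: padded decomposition for minor-free graphs. STOC 2014.

[3] I. Abraham and O. Neiman. Using petal-decompositions to build a low stretch spanning tree. STOC 2012.

[4] N. Alon, R. Karp, D. Peleg and D. West. A graph-theoretic game and its application to the $k$-server problem. *SIAM J. Comput.*, 1995.

[5] I. Althöfer, G. Das, D. Dobkin, D. Joseph and J. Soares. On sparse spanners of weighted graphs. *Discrete Comput. Geom.*, 1993.

[6] R. Andersen and U. Feige. Interchanging distance and capacity in probabilistic mappings. arXiv:0907.3631.

[7] Y. Bartal. Probabilistic approximation of metric spaces and its algorithmic applications. FOCS 1996.

[8] H.-C. Chang, J. Conroy, W. Eliot, H. Le and Vinayak. Peeling half the onion: embedding $k$-outerplanar graphs into $\ell_1$ and trees with a polynomial distortion (in $k$). arXiv:2610.10888.

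[9] C. Chekuri, A. Gupta, I. Newman, Y. Rabinovich and A. Sinclair. Embedding $k$-outerplanar graphs into $\ell_1$. *SIAM J. Discrete Math.*, 2006.

[10] M. Elkin, Y. Emek, D. Spielman and S.-H. Teng. Lower-stretch spanning trees. STOC 2005.

[11] M. Englert, A. Gupta, R. Krauthgamer, H. Räcke, I. Talgam-Cohen and K. Talwar. Vertex sparsifiers: new results from old techniques. *SIAM J. Comput.*, 2014.

[12] J. Fakcharoenphol, S. Rao and K. Talwar. A tight bound on approximating arbitrary metrics by tree metrics. STOC 2003.

[13] A. Gupta, I. Newman, Y. Rabinovich and A. Sinclair. Cuts, trees and $\ell_1$-embeddings of graphs. *Combinatorica*, 2004.

[14] M. Hajiaghayi. Logarithmic embeddings into probabilistic spanning trees for distances and capacities. arXiv:2611.05189.

[15] J. R. Lee and A. Sidiropoulos. Pathwidth, trees, and random embeddings. *Combinatorica*, 2013.

[16] W. Mader. Homomorphieeigenschaften und mittlere Kantendichte von Graphen. *Math. Ann.*, 1967.
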